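# Zero-free regions and the 1/N expansion for complex matrix integrals and lattice Yang–Mills theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that integrals of $\exp(N^2S)$ over products of compact classical groups do not vanish when the complex trace polynomial $S$ is locally small. The smallness condition depends neither on $N$ nor on the number of matrices. In this region we establish the full $1/N$ expansion, with remainder $O(m!\,(400/N)^m)$ at order $m$. The factorial is optimal. This answers a question of Collins, Guionnet and Maurel-Segala. For lattice Yang–Mills theory, it follows that the strong-coupling series converges in a disc of 't Hooft couplings independent of $N$ and of the volume. We also obtain an area law and a mass gap with constants independent of $N$.

## 1. Introduction

### 1.1. Previous results

**Matrix integrals.** Let
$$Z_N(z)=\int_{U(N)^p}\exp\big(zN\operatorname{Tr}V(U_i,U_i^{-1},A_j^N)\big)\,dU, \tag{1}$$
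where $V$ is a noncommutative polynomial and the $A_j^N$ are bounded deterministic matrices.

Collins [Co] proved that each Taylor coefficient of $N^{-2}\log Z_N$ converges. Collins, Guionnet and Maurel-Segala [CGM] proved that $N^{-2}\log Z_N(z)$ itself converges when $z$ is small and the exponent is real. Their introduction leaves convergence for complex $z$ as an open question. For real exponents, Guionnet and Novak [GN] obtained the higher orders, and Buc-d'Alché [Bu] interpreted them in terms of maps.

For complex exponents, the main obstacle is that zeros of $Z_N$ might approach the origin. Novak [No] excluded this, and proved the full expansion, for two integrals: the $U(N)$ Harish-Chandra–Itzykson–Zuber (HCIZ) and Brézin–Gross–Witten (BGW) integrals. His proof uses their character expansions.

**Lattice Yang–Mills theory.** Here the weight is $\exp(N\beta\sum_p\operatorname{Re}\operatorname{Tr}U_p)$. The 't Hooft regime is that of $\beta$ independent of $N$.

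- The Osterwalder–Seiler expansion [OS] gives analyticity, a mass gap and an area law. In this normalization it requires $|\beta|\lesssim N^{-2}$.
- Chatterjee [Ch] constructed the large-$N$ limit for small real $\beta$. Chatterjee and Jafarov [CJ] proved a $1/N$ expansion for $SO(N)$ on an interval of $\beta$ that depends on the order. See [Ja] for $SU(N)$. Lemoine [Le] obtained an all-order expansion for a different model, the real $U(N)$ heat-kernel action.
- Shen, Zhu and Zhu [SZZ] proved a mass gap for real $\beta$ in the 't Hooft regime for $SU(N)$ and $SO(N)$. See [Ni] for $U(N)$.
- Cao, Nissim and Sheffield proved a $U(N)$ area law with an $N$-independent rate for $\beta\lesssim 1/N$ [CNS1]. They then reached the 't Hooft regime [CNS2], but with a rate that decays with $N$. The introduction of [CNS1] points out this loss and raises the problem of quantitative convergence rates in that regime.

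### 1.2. Setting

Let $G$ be $U(N)$, $SU(N)$, $O(N)$, $SO(N)$ or $Sp(N)$. The last is the compact symplectic group of $N\times N$ matrices, with $N$ even. Let $E$ be a finite set. All integrals are against Haar probability measure on $G^E$, and $\operatorname{tr}=N^{-1}\operatorname{Tr}$.

A *word* of length $n\ge1$ is a formal expression
$$w=U_{e_1}^{\pm1}A_1\cdots U_{e_n}^{\pm1}A_n,$$
taken up to cyclic rotation. Here $e_i\in E$, and the $A_i$ are arbitrary complex matrices of operator norm at most 1. The symbols $U_e^{\pm1}$ are the *letters with label $e$*. Words need not be reduced.

A *monomial* is a formal commutative product $M=\operatorname{tr}w_1\cdots\operatorname{tr}w_k$, with the empty product equal to 1. Let $d_e(M)$ be the number of its letters with label $e$, and put $d(M)=\sum_e d_e(M)$. As a function on $G^E$, every monomial satisfies $|M|\le1$.

An *action* is a countable sum $S=\sum_{M\ne1}S_MM$ with complex coefficients. For a positive weight $\omega$ on monomials, put
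$$\|S\|_\omega=\max_{e\in E}\sum_M|S_M|\,d_e(M)\,\omega(M).$$
For a number $r$, the notation $\|S\|_r$ refers to $\omega(M)=r^{d(M)}$. Define
$$Z(S)=\int\exp(N^2S),\qquad \langle f\rangle_S=\frac1{Z(S)}\int f\exp(N^2S),$$
and let $\kappa_S$ denote joint cumulants for $\langle\cdot\rangle_S$. Throughout,
$$\lambda=2\cdot10^7,\qquad C=100\lambda .$$

### 1.3. Results

**Theorem 1 (no zeros).** *For every $N$, $G$ and $E$, if $\|S\|_\lambda\le1$ then $Z(S)\neq0$. If $\|S\|_\lambda\le\frac12$, then $|\langle M\rangle_S|\le(3\lambda)^{d(M)}$ for every monomial $M$.*

We can therefore define $F=N^{-2}\log Z(S)$ by continuation along $tS$, $0\le t\le1$.

**Theorem 2 (expansion).** *Suppose $\|S\|_C\le1$. Let $M_1,\dots,M_n$ be nonconstant monomials of total degree $\ell$, and put $W=N^{2n-2}\kappa_S(M_1,\dots,M_n)$. There are coefficients $W_j,F_j$ such that, for all $N$ and all $m\ge0$,*
$$\Big|W-\sum_{j<m}\frac{W_j}{N^j}\Big|\le n!\,C^\ell\,m!\Big(\frac{400}N\Big)^m,\qquad 
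\Big|F-\sum_{j<m}\frac{F_j}{N^j}\Big|\le|E|\,m!\Big(\frac{400}N\Big)^m. \tag{2}$$
*The coefficients have the following properties.*

- *They are holomorphic in $S$, with $|W_j|\le n!\,C^\ell j!\,400^j$ and $|F_j|\le|E|\,j!\,400^j$.*
- *Within each family of groups, they depend on $N$ only through normalized traces of products of the deterministic matrices and, for $O$, $SO$ and $Sp$, their transposes $A^\sharp$ defined in §2. In particular, they are independent of $N$ if all these matrices are the identity.*
- *For $U(N)$ and $SU(N)$, they vanish for odd $j$.*

Taking $m=\lfloor N/400\rfloor$ gives an error exponentially small in $N$. We show in §4.3 that $m!$ cannot be replaced by $c^m(m!)^\sigma$ with $\sigma<1$.

**Corollary 3 (the question of [CGM]).** *In (1), let $V$ be any complex polynomial. Suppose the $A_j^N$ are uniformly bounded in norm and the normalized traces of their products converge. Then there is $z_0>0$ such that no $Z_N$ vanishes on $|z|\le z_0$, and $N^{-2}\log Z_N$ converges uniformly there. The same holds for the other groups, provided that for $O$, $SO$ and $Sp$ the products may also contain the $(A_j^N)^\sharp$.*

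Theorems 1 and 2 cover, in particular, the complex orthogonal and symplectic HCIZ and BGW integrals.

Now let $E$ be the edge set of a finite box in $\mathbb Z^\nu$, $\nu\geq2$. Put
$$S=\frac\beta2\sum_p\big(\operatorname{tr}U_p+\operatorname{tr}U_p^{-1}\big),\qquad \beta_0=\frac1{2(\nu-1)C^4},$$
where $p$ runs over the plaquettes. Write $U_\gamma$ for the holonomy of a loop $\gamma$ and $|\gamma|$ for its length.

Set $q=0$ for $U(N)$ and $q=N$ for $SU(N)$ with $N\ge2$. Set $q=2$ for $O(N)$, for $Sp(N)$, and for $SO(N)$ with $N$ even. Let $\operatorname{area}(\gamma)$ be the least number of oriented plaquettes, with repetitions allowed, whose boundaries sum to $\gamma$ modulo $q$.

Let $\tau(\gamma_1,\dots,\gamma_n)$ be the least number of plaquettes that form a connected family together with the loops. Here two members of a family are adjacent if they share an edge.

**Theorem 4 (lattice Yang–Mills).** *The following hold for all complex $|\beta|\le\beta_0$, all $N$ and all boxes.*

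*(a) The partition function is nonzero, and (2) holds with coefficients independent of $N$.*

*(b) For the groups for which $q$ was defined,*
$$|\langle\operatorname{tr}U_\gamma\rangle|\le C^{|\gamma|}(|\beta|/\beta_0)^{\operatorname{area}(\gamma)}.$$
*For an $a\times b$ rectangle, $|\langle\operatorname{tr}U_\gamma\rangle|\le(C^4|\beta|/\beta_0)^{ab}$.*

*(c) For all five families of groups,*
$$|\kappa(\operatorname{tr}U_{\gamma_1},\dots,\operatorname{tr}U_{\gamma_n})|\le n!\,N^{2-2n}\,C^{\sum|\gamma_i|}\,(|\beta|/\beta_0)^{\tau(\gamma_1,\dots,\gamma_n)}.$$

*(d) For $|\beta|<\beta_0$, the cumulants, the free energy $F/|E|$ and all their $1/N$ coefficients converge as the box increases to $\mathbb Z^\nu$. The limits are holomorphic in $\beta$ and satisfy the same estimates.*

Since $\tau(\gamma_1,\gamma_2)$ is at least the $\ell^\infty$ distance between the loops, (c) gives a mass gap of at least $\log(\beta_0/|\beta|)$ for every $N$.

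**What is new.** To my knowledge, the following were not known:

- an $N$-independent zero-free region for general potentials, even with one matrix variable and external matrices;
- such a region uniformly in the volume;
- the factorial remainder bound (2);
- an expansion for the Wilson action on a coupling range independent of the order;
- a finite-$N$ area law in the 't Hooft regime with $N$-independent constants.

The numerical constants are not optimized. For real $\beta$, the intervals in [SZZ, CNS2] are much longer than ours.

### 1.4. Method

Part of our method resembles an idea from the work of Bonzom, Chapuy and Dołęga [BCD] on monotone Hurwitz numbers and the BGW integral. They encode all the Virasoro constraints in one evolution equation, made of a degree operator and a cut-and-join operator. They treat $u=1/N$ as a free variable, and substitute an integer $N$ only after a truncation that removes the poles.

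We work with analogous operators for arbitrary words. In a suitable norm, the degree operator dominates the cut-and-join operator up to degree $K$ whenever $|u|\le1/(100K)$. We use the truncated equation to deform $N^2S$ into a constant. The discarded terms accumulate into an action that is small *without* the factor $N^2$, so an ordinary high-temperature argument applies to it.

The deformation is modelled on Lüscher's trivializing maps [Lü] and on the approximate transport of Figalli and Guionnet [FG]. See also [JNP] for expansions of transport maps in real Hermitian models. We use only integration by parts, which allows complex actions. Our weights are a variant of the Catalan weights used for loop equations, for example in [Ch].

## 2. The cut-and-join operator

### 2.1. Algebra

Let $(X_a)$ be an orthonormal basis of the Lie algebra of $G$. The inner product is $N\operatorname{Tr}X^*Y$ for $U$ and $SU$, and $\frac N2\operatorname{Tr}X^*Y$ otherwise.

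Put $Y^\sharp=Y^T$ for $O$ and $SO$. For $Sp$, put $Y^\sharp=\Omega Y^T\Omega^{-1}$, where $\Omega$ is the standard symplectic matrix. In these cases $\sharp$ preserves norms, reverses products, and equals inversion on $G$.

With $u=1/N$, the standard completeness relations (see, for example, [Lé]) are
$$\begin{aligned}
\sum_aX_aYX_a&=-\operatorname{tr}(Y)I+\eta uY^\sharp+\zeta u^2Y,\\
N^2\sum_a\operatorname{tr}(X_aY)\operatorname{tr}(X_aY')&=-\operatorname{tr}(YY')+|\eta|\operatorname{tr}(Y^\sharp Y')+\zeta\operatorname{tr}Y\operatorname{tr}Y'.
\end{aligned}\tag{3}$$
Here $(\eta,\zeta)$ is $(0,0)$ for $U$, $(0,1)$ for $SU$, $(1,0)$ for $O$ and $SO$, and $(-1,0)$ for $Sp$.

Let $\partial_{e,a}$ be the derivative along $U_e\mapsto\exp(sX_a)U_e$. Define
$$\Delta=\sum_{e,a}\partial_{e,a}^2,\qquad \Gamma(f,g)=N^2\sum_{e,a}\partial_{e,a}f\,\partial_{e,a}g.$$
Invariance of Haar measure gives, for complex $C^2$ functions $f$ and $\Phi$,
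$$\int\big(N^2\Delta f+\Gamma(\Phi,f)\big)\exp\Phi=0. \tag{4}$$

Write $\mathsf DM=d(M)M$ and $\iota(P,M)=\sum_ed_e(P)d_e(M)$.

**Lemma 5.** *On monomials,*
$$\Delta=-\mathsf D+B_u,\qquad B_u=B+uT+u^2J,$$
*where the operators have the following form. Write $d=d(M)$.*

1. *$BM$ has one term for each ordered pair of distinct letters with the same label in the same word. Suppose the word has length $n$ and the second letter lies $k$ steps after the first. Then the term replaces this word by two, of lengths $(k,n-k)$ or $(k-1,n-k-1)$, with a sign. A trace of length zero is a scalar of modulus at most 1. No $d_e$ increases.*
2. *$TM$ is a sum of at most $d^2$ signed monomials with the same word lengths and the same $d_e$ as $M$. For $U$ and $SU$, $T=0$.*
3. *$JM$ is a sum of at most $2d^2$ signed monomials with the same $d_e$ as $M$. In each, either the word lengths are unchanged or two of them are replaced by their sum.*
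4. *$\Gamma(P,M)$ is a sum of at most $2\iota(P,M)$ signed monomials with $d_e=d_e(P)+d_e(M)$. Their word lengths are those of $PM$, except that one length from $P$ and one from $M$ may be replaced by their sum.*

*The rules for $B,T,J,\Gamma$ involve $N$ only through the scalars in item 1.*

*Proof.* The derivative $\partial_{e,a}$ replaces a letter $U_e$ by $X_aU_e$, or a letter $U_e^{-1}$ by $-U_e^{-1}X_a$. There are three cases for the two derivatives in $\Delta$.

If both act on the same letter, (3) gives the factor $-1+\eta u+\zeta u^2$. This produces $-\mathsf D$, and at most $d$ terms each of $T$ and $J$.

If they act on distinct letters of one word, apply the first line of (3). Writing $U=U_e$, its first term gives
$$\begin{aligned}
\operatorname{tr}(UbUc)&\longmapsto-\operatorname{tr}(Ub)\operatorname{tr}(Uc),\\
\operatorname{tr}(U^{-1}bU^{-1}c)&\longmapsto-\operatorname{tr}(U^{-1}b)\operatorname{tr}(U^{-1}c),\\
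\operatorname{tr}(UbU^{-1}c)&\longmapsto\operatorname{tr}(b)\operatorname{tr}(c).
\end{aligned}$$
These terms define $B$. The other two terms contribute at most one monomial each to $T$ and $J$, in which we cancel no letters.

If the derivatives act on different words, the second line of (3) gives at most two terms of $J$. The same line gives item 4. ∎

We use these rules to define the operators on formal sums, with $u$ allowed to be any complex number.

### 2.2. Weights

Fix a real number $K>0$ and put $R=10^4$. Define
$$a(n)=\frac1{n^2}+\frac K{(K+n)^2},\qquad \rho(0)=1,\qquad \rho(n)=\frac{R^na(n)}{100}\quad(n\ge1).$$
The function $a$ is decreasing on $(0,\infty)$. It satisfies $a(n/2)\le4a(n)$, $1\le a(1)\le\frac54$ and $\sum_{n\ge1}a(n)<3$. Also $a(n)\ge1/(4K)$ for $n\le K$. Consequently
$$100\rho(n)\le\rho(n+1)\le R\rho(n)\qquad(n\ge0), \tag{5}$$
$$\sum_{k=1}^{n-1}\rho(k)\rho(n-k)\le0.24\,\rho(n), \tag{6}$$
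$$\rho(n+n')\le400K\rho(n)\rho(n')\qquad(n,n'\ge1,\ n+n'\le K). \tag{7}$$
For (6), use
$$\sum_ka(k)a(n-k)\le2\sum_{k\le n/2}a(k)\cdot4a(n)\le24a(n).$$
For (7), use $a(n+n')\le a(n)$ and $a(n')\ge1/(4K)$.

Let $\rho(M)$ be the product of $\rho$ over the word lengths of $M$. By (5),
$$100^{d(M)}\le\rho(M)\le R^{d(M)}.$$
Write $|f|_\rho=\sum_M|f_M|\rho(M)$, including the constant term.

**Lemma 6.** *For monomials $P$ and $M$,*
$$|BM|_\rho\le0.24\,d(M)\rho(M),\qquad |\Gamma(P,M)|_\rho\le2\iota(P,M)R^{d(P)}\rho(M).$$
*If $d(M)\le K$ and $|u|\le1/(100K)$, then $|B_uM|_\rho\le\frac13d(M)\rho(M)$.*

*Proof.* For $B$, fix the first letter of the pair and sum over $k$, using (6) and the monotonicity of $\rho$. For $\Gamma$, use $\rho(n+n')\le R^{n'}\rho(n)$, which holds for all $n,n'\geq0$ by (5). For the last claim, Lemma 5 and (7) give, with $d=d(M)\geq1$,
$$\frac{|B_uM|_\rho}{d\,\rho(M)}\le0.24+|u|d+800K|u|^2d\le0.24+0.01+0.08<\tfrac13.\qquad∎$$

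We will repeatedly use the following immediate consequence of the definitions:
$$\sum_P|f_P|\,\omega(P)\,\iota(P,M)\le d(M)\,\|f\|_\omega. \tag{8}$$

## 3. Proof of Theorem 1

Put $K=N/100$, $u=1/N$ and $\varepsilon=10^{-3}$. The hypothesis $\|S\|_\lambda\le1$ implies $\|S\|_{2R}\le\varepsilon$. Define
$$B'M=\begin{cases}B_uM,&d(M)\le K,\\ BM,&d(M)>K,\end{cases}\qquad 
HM=\begin{cases}0,&d(M)\le K,\\ (NT+J)M,&d(M)>K.\end{cases}$$
Then
$$\Delta=-\mathsf D+B'+N^{-2}H, \tag{9}$$
and $|B'M|_\rho\le\frac13d(M)\rho(M)$ for every $M$.

For each weight, the actions of finite norm form a Banach space. At fixed $N$ and $E$, a monomial has $C^2$ norm $O(d(M)^2)$. Hence convergence in $\|\cdot\|_r$ with $r>1$ implies convergence in $C^2(G^E)$. All the series below converge absolutely, so their formal identities also hold as identities of functions.

### Step 1. Solving the truncated equation

Let $\Pi$ delete the constant term. Since $B'$ increases no $d_e$,
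$$\|\Pi B'\mathsf D^{-1}g\|_\rho\le\tfrac13\|g\|_\rho .$$
By Lemmas 5 and 6,
$$\|\Gamma(S,\mathsf D^{-1}g)\|_\rho\le\max_e\sum_{P,M}|S_P||g_M|\frac{2\iota(P,M)}{d(M)}\big(d_e(P)+d_e(M)\big)R^{d(P)}\rho(M).$$

In the part containing $d_e(M)$, sum first over $P$ using (8). This part is at most $2\|S\|_R\|g\|_\rho$.

In the part containing $d_e(P)$, drop $1/d(M)$ and sum first over $M$ using (8). Since $d(P)\le2^{d(P)}$, this part is at most $2\|S\|_{2R}\|g\|_\rho$.

Thus, for $0\le t\le1$, the linear operator in the equation
$$g_t=S+\Pi B'\mathsf D^{-1}g_t+t\,\Gamma(S,\mathsf D^{-1}g_t)$$
has norm at most $\frac13+4\varepsilon<\frac12$. The equation therefore has a solution, continuous in $t$, with
$$\|g_t\|_{100}\le\|g_t\|_\rho\le2\varepsilon. \tag{10}$$
Put $f_t=\mathsf D^{-1}g_t$, and let $c_t$ be the constant term of $B'f_t$. Then $c_t$ is continuous in $t$, and
$$S+(-\mathsf D+B')f_t+t\,\Gamma(S,f_t)=c_t. \tag{11}$$

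### Step 2. Transporting the error

The series $h_t=Hf_t$ has no constant term. If $HM\neq0$, then $N<100d$, where $d=d(M)$. So the absolute values of the coefficients of $HM$ sum to at most $102d^3$. Since $d^2\le4^{d-1}$, (10) gives
$$\|h_t\|_{25}\le\tfrac{102}4\|g_t\|_{100}\le51\varepsilon. \tag{12}$$

Write $\Gamma_tQ=\Gamma(f_t,Q)$. For $1\le r\le100$,
$$\|\Gamma_tQ\|_r\le\max_e\sum_{P,M}|(g_t)_P||Q_M|\frac{2\iota(P,M)}{d(P)}\big(d_e(P)+d_e(M)\big)r^{d(P)+d(M)}.$$
Applying (8) to the two parts as before bounds this by
$$2\|g_t\|_r\big(\|Q\|_r+\|\mathsf DQ\|_r\big)\le8\varepsilon\|\mathsf DQ\|_r.$$
Since $d\le n2^{d/n}$, we obtain, for every integer $n\ge1$,
$$\|\Gamma_tQ\|_r\le8\varepsilon n\,\|Q\|_{2^{1/n}r}. \tag{13}$$

We now use Ovsyannikov's classical iteration. Define
$$Q_t=\sum_{n\ge0}\ \int_{t\le t_1\le\dots\le t_{n+1}\le1}\Gamma_{t_1}\cdots\Gamma_{t_n}h_{t_{n+1}}\,dt_1\cdots dt_{n+1}.$$
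Apply (13) $n$ times, passing from radius $25/2$ to radius $25$, and then apply (12). The $n$th term has $\|\cdot\|_{12}$ norm at most
$$51\varepsilon\,\frac{(8\varepsilon n)^n}{(n+1)!}\le51\varepsilon(24\varepsilon)^n.$$
Hence the series converges uniformly in $t$, and
$$\|Q_t\|_{12}\le53\varepsilon<\tfrac14. \tag{14}$$
It satisfies $Q_t=\int_t^1(h_s+\Gamma_sQ_s)\,ds$. By (13) with $n=1$, it is $C^1$ in the norm $\|\cdot\|_6$, and
$$\dot Q_t+Hf_t+\Gamma(f_t,Q_t)=0,\qquad Q_1=0. \tag{15}$$

### Step 3. An exact identity

Let $\Phi_t=N^2tS+Q_t$. Differentiate $\int\exp\Phi_t$ and add (4) with $f=f_t$:
$$\frac d{dt}\int\exp\Phi_t=\int\Big(N^2\big[S+\Delta f_t+t\Gamma(S,f_t)\big]+\dot Q_t+\Gamma(Q_t,f_t)\Big)\exp\Phi_t.$$
By (9), (11) and (15), the expression in large parentheses is the constant $N^2c_t$. Therefore
$$Z(S)=\exp\Big(N^2\int_0^1c_t\,dt\Big)\int\exp Q_0. \tag{16}$$

### Step 4. The remaining integral

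The following is a standard high-temperature estimate of Kirkwood–Salsburg type. We include its proof.

**Lemma 7.** *If $\|Q\|_2\le\frac14$, then $\int\exp Q\ne0$.*

*Proof.* For $V\subset E$, let $Q^V$ be the sum of the terms of $Q$ whose labels all lie in $V$. Put $Z_V=\int\exp Q^V$. We prove by induction on $|V|$ that $Z_V\ne0$ and
$$\Big|\int\varphi\exp Q^V\Big|\le2^{|Y\cap V|}\sup|\varphi|\;|Z_V| \tag{17}$$
for every continuous $\varphi$ depending only on the variables in a set $Y\subset E$.

The case $V=\emptyset$ is clear. Otherwise take any $e\in V$, and put $V'=V\setminus\{e\}$ and $\psi=Q^V-Q^{V'}$. Every monomial $M$ in $\psi$ contains the label $e$ and involves at most $d(M)$ labels. Expanding $\psi^n$ and applying the induction hypothesis gives
$$\Big|\int\varphi\,\psi^n\exp Q^{V'}\Big|\le4^{-n}\,2^{|Y\cap V'|}\sup|\varphi|\;|Z_{V'}|. \tag{18}$$
Note that $\exp(1/4)<4/3$. Taking $\varphi=1$ and summing the exponential series gives $|Z_V|\ge\frac23|Z_{V'}|>0$.

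If $Y\cap V=\emptyset$, then (17) follows from independence. Otherwise choose $e\in Y\cap V$. By (18), the left side of (17) is at most
$$\tfrac43\,2^{|Y\cap V|-1}\sup|\varphi|\;|Z_{V'}|.$$
Since $|Z_{V'}|\le\frac32|Z_V|$, this proves (17). ∎

By (14), (16) and Lemma 7, $Z(S)\ne0$.

### Step 5. Expectations

Suppose $\|S\|_\lambda\le\frac12$ and $d=d(M)\ge1$. For complex $s$ with $|s|\le(3d\lambda^d)^{-1}$, consider the action
$$S'=N^{-2}\sum_{k\ge1}\frac{(-1)^{k-1}}k s^kM^k=N^{-2}\log(1+sM).$$
It satisfies $\|S'\|_\lambda\le d\sum_{k\ge1}(3d)^{-k}\le\frac12$. Hence
$$0\ne Z(S+S')=Z(S)\big(1+s\langle M\rangle_S\big)$$
for all such $s$. This forces $|\langle M\rangle_S|<3d\lambda^d\le(3\lambda)^d$. Theorem 1 is proved. ∎

## 4. The 1/N expansion

### 4.1. One observable

In this subsection we assume only that $\|S\|_{2\lambda}\le\frac12$. Let $S^{(i)}$ be the part of $S$ of degree $i$, and put $S(z)=\sum_iz^iS^{(i)}$. Theorem 1 applies to $S(z)$ for $|z|\le2$. By Cauchy's estimate,
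$$\langle M\rangle_{S(z)}=\sum_{k\ge0}y_k(M)z^k,\qquad |y_k(M)|\le2^{-k}(3\lambda)^{d(M)}. \tag{19}$$
Extend $y_k$ linearly. Comparing coefficients of $z^k$ in (4), with $\Phi=N^2S(z)$, gives
$$d(M)\,y_k(M)=y_k(B_{1/N}M)+\sum_{i=1}^ky_{k-i}\big(\Gamma(S^{(i)},M)\big),\qquad y_k(1)=\delta_{k0}. \tag{20}$$

For each integer $K\ge1$, this system closes on the pairs $(k,M)$ with $k+d(M)\le K$. We now solve it with $1/N$ replaced by a complex variable $u$.

Consider bounded families $x=(x_k(M))$ indexed by these pairs, with norm
$$\sup_{k,M}\,2^k|x_k(M)|/\rho(M),$$
where $\rho$ is the weight with parameter $K$. Define an operator $\mathcal A_u$ by $(\mathcal A_ux)_k(1)=0$ and
$$(\mathcal A_ux)_k(M)=\frac1{d(M)}\Big[x_k(B_uM)+\sum_{i=1}^kx_{k-i}\big(\Gamma(S^{(i)},M)\big)\Big]\qquad(M\neq1).$$
For $|u|\le1/(100K)$, Lemma 6 and (8) give
$$\|\mathcal A_u\|\le\tfrac13+2\|S\|_{2R}\le\tfrac12.$$

Let $\delta$ be the indicator of the pair $(0,1)$. The unique bounded solution of $x=\delta+\mathcal A_ux$ is
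$$x(u)=\sum_{n\ge0}\mathcal A_u^n\delta, \tag{21}$$
and $x(u)-\delta$ has norm at most 1. The series converges uniformly, so it is holomorphic in $u$ and in $S$. Each entry of each term is a polynomial in $u$ that does not depend on $K$. It involves $N$ only through the scalars of Lemma 5, and it is even in $u$ if $T=0$.

Fix $M$ with $d=d(M)\ge1$, fix $k$, and take $K=k+d$. Write $x_k(M;u)=\sum_jx_{k,j}(M)u^j$. By Cauchy's estimate,
$$|x_{k,j}(M)|\le2^{-k}R^d(100K)^j. \tag{22}$$
If $N\ge100K$, then (19), (20) and uniqueness give $y_k(M)=x_k(M;1/N)$.

We claim that for **every** $N$ and every $m\geq0$,
$$\Big|y_k(M)-\sum_{j<m}\frac{x_{k,j}(M)}{N^j}\Big|\le3\cdot2^{-k}(3\lambda)^d\Big(\frac{200K}N\Big)^m. \tag{23}$$
Put $\theta=100K/N$.

- If $\theta\le\frac12$, the left side is the tail of the Taylor series. Use (22) and $\sum_{j\ge m}\theta^j\le2\theta^m$.
- If $\theta>\frac12$, bound each term separately by (19) or (22). Then use $1+\sum_{j<m}\theta^j\le3(2\theta)^m$.

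This proves (23).

Since $K^m\le2^mm!\exp(K/2)$ and $\sum_{K\ge1}2^{-K}\exp(K/2)<5$,
$$\sum_{k\ge0}2^{-k}(k+d)^m\le5\cdot2^{d+m}m!.$$
Define $W_j(M;S)=\sum_kx_{k,j}(M)$. Sum (22) and (23) over $k$, and use $15(6\lambda)^d\le C^d$. We obtain
$$|W_j(M;S)|\le C^dj!\,400^j,\qquad \Big|\langle M\rangle_S-\sum_{j<m}\frac{W_j(M;S)}{N^j}\Big|\le C^dm!\Big(\frac{400}N\Big)^m. \tag{24}$$

### 4.2. Proofs of Theorem 2 and Corollary 3

Suppose $\|S\|_C\le1$, so that $\|S\|_{2\lambda}\le\frac1{50}$. Put
$$S_s=S+\sum_{i=2}^ns_iM_i,\qquad |s_i|\le\frac1{n(8\lambda)^{d(M_i)}}.$$
Then $\|S_s\|_{2\lambda}\le\frac1{50}+\frac14$, so (24) holds throughout this polydisc. Moreover,
$$W=\partial_{s_2}\cdots\partial_{s_n}\langle M_1\rangle_{S_s}\big|_{s=0}.$$
Define $W_j$ by applying the same derivatives to $W_j(M_1;S_s)$. Cauchy's estimate multiplies the bounds in (24) by
$$n^{n-1}\prod_{i\ge2}(8\lambda)^{d(M_i)}\le n!\prod_{i\ge2}C^{d(M_i)},$$
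where we used $n^{n-1}\le3^{n-1}n!$. This proves the bounds for $W$ and $W_j$.

For the free energy, use
$$F=\int_0^1\sum_MS_M\langle M\rangle_{tS}\,dt,\qquad F_j:=\int_0^1\sum_MS_MW_j(M;tS)\,dt,$$
together with (24) and $\sum_M|S_M|C^{d(M)}\le|E|$. The remaining properties of the coefficients are inherited from (21). Theorem 2 is proved. ∎

For Corollary 3, rescale the $A_j^N$ to have norm at most 1. Terms of $V$ without letters contribute an explicit convergent summand to $N^{-2}\log Z_N$, so we may remove them. Then $S=z\operatorname{tr}V$ satisfies $\|S\|_C\le1$ on a disc independent of $N$. On this disc $Z_N\ne0$ and $F=F_0+O(1/N)$ uniformly.

By (21) at $u=0$, $F_0$ is a series of fixed polynomials in $z$ and in normalized traces of products of the deterministic matrices. The series is dominated uniformly in $N$ and $z$, and each term converges by hypothesis. Hence $F_0$ converges uniformly. ∎

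### 4.3. The factorial is optimal

Take one matrix in $U(N)$ and $S=z(\operatorname{tr}U+\operatorname{tr}U^{-1})$. By Schur–Weyl duality, $\int|\operatorname{Tr}U|^{2k}$ equals $k!$ for $k\le N$, and equals $k!-1$ for $k=N+1$. Hence
$$F=z^2-\frac{N^{2N}}{((N+1)!)^2}z^{2N+2}+O(z^{2N+4}).$$
Comparing Taylor coefficients in (2) as $N\to\infty$ gives $F_0=z^2$ and $F_j=0$ for $j\ge1$. So the remainder at every order $m\ge1$ is $F-z^2$.

By Cauchy's estimate, its supremum on any small disc $|z|\le r$ is at least $r^{2N+2}/(N+1)^2$. A uniform bound $c^m(m!)^\sigma N^{-m}$ with $0<\sigma<1$ would give $O(\exp(-c'N^{1/\sigma}))$ after optimizing over $m$. This is a contradiction.

## 5. Proof of Theorem 4

**(a)** Each edge lies in at most $2(\nu-1)$ plaquettes, so $\|S\|_C\le|\beta|/\beta_0$. Theorems 1 and 2 apply.

We will use the Schwarz lemma in the following form. If a function is holomorphic and bounded by $L$ on $|\beta|\le\beta_0$, and vanishes to order $k$ at 0, then its modulus is at most $L(|\beta|/\beta_0)^k$.

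**(b)** The coefficient of $\beta^k$ in $\int\operatorname{tr}U_\gamma\,\exp(N^2S)$ is a linear combination of integrals
$$\int\operatorname{tr}U_\gamma\prod_{i=1}^k\operatorname{tr}U_{p_i}$$
over oriented plaquettes $p_i$. The group $G$ contains the scalar $q$th roots of unity, and all unit scalars if $q=0$. Multiplying one edge variable at a time by such a scalar shows that the integral vanishes unless $\gamma+\sum_i\partial p_i\equiv0$ modulo $q$.

Therefore $\langle\operatorname{tr}U_\gamma\rangle$ vanishes to order at least $\operatorname{area}(\gamma)$. It is bounded by $C^{|\gamma|}$, by (2) with $m=0$. The Schwarz lemma gives the first bound.

For an $a\times b$ rectangle, project a spanning chain onto the plane of the rectangle. A finite 2-chain in $\mathbb Z^2$ is determined modulo $q$ by its boundary. So each of the $ab$ enclosed plaquettes occurs in the projection, and $\operatorname{area}(\gamma)=ab$. Since $|\gamma|\le4ab$, the second bound follows.

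**(c)** The coefficient of $\beta^k$ in the cumulant is
$$\frac{(N^2/2)^k}{k!}\sum_{p_1,\dots,p_k}\kappa_0\big(\operatorname{tr}U_{\gamma_1},\dots,\operatorname{tr}U_{\gamma_n},\operatorname{tr}U_{p_1},\dots,\operatorname{tr}U_{p_k}\big), \tag{25}$$
where the $p_i$ are oriented plaquettes and $\kappa_0$ is the cumulant under Haar measure. By independence of the edge variables, a term vanishes unless its loops and plaquettes form a connected family. Hence the cumulant vanishes to order at least $\tau(\gamma_1,\dots,\gamma_n)$. Apply (2) with $m=0$ and the Schwarz lemma.

**(d)** By connectedness, (25) is independent of the box once the box contains the $\ell^\infty$ neighbourhood of radius $k$ of the loops. This threshold does not depend on $N$.

The expansion (2) is uniform in $\beta$. Hence the coefficient of $\beta^k$ in $W_j$ is the $j$th asymptotic coefficient of $N^{2n-2}$ times (25), and it stabilizes as well.

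For $F$, the Taylor coefficients are given by the same connected sums with no loops. By translation invariance, the coefficient of $\beta^k$ in $F/|E|$, or in $F_j/|E|$, is a finite sum over cluster shapes. Each shape is weighted by its number of translates in the box divided by $|E|$, and these weights converge.

All the functions concerned are bounded on $|\beta|\le\beta_0$ uniformly in the box, and their Taylor coefficients converge. They therefore converge locally uniformly on $|\beta|<\beta_0$, and the estimates pass to the limit. ∎

## References

[BCD] V. Bonzom, G. Chapuy, M. Dołęga, *b-monotone Hurwitz numbers: Virasoro constraints, BKP hierarchy, and O(N)-BGW integral*, arXiv:2109.01499.

[Bu] T. Buc-d'Alché, *Topological expansion of unitary integrals and maps*, arXiv:2304.12785.

[CGM] B. Collins, A. Guionnet, E. Maurel-Segala, *Asymptotics of unitary and orthogonal matrix integrals*, arXiv:math/0608193.

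[Ch] S. Chatterjee, *Rigorous solution of strongly coupled SO(N) lattice gauge theory in the large N limit*, Comm. Math. Phys. 366 (2019).

[CJ] S. Chatterjee, J. Jafarov, *The 1/N expansion for SO(N) lattice gauge theory at strong coupling*, arXiv:1604.04777.

[CNS1] S. Cao, R. Nissim, S. Sheffield, *Expanded regimes of area law for lattice Yang–Mills theories*, arXiv:2505.16585.

[CNS2] S. Cao, R. Nissim, S. Sheffield, *Dynamical approach to area law for lattice Yang–Mills*, preprint, 2025.

[Co] B. Collins, *Moments and cumulants of polynomial random variables on unitary groups, the Itzykson–Zuber integral, and free probability*, Int. Math. Res. Not. (2003), 953–982.

[FG] A. Figalli, A. Guionnet, *Universality in several-matrix models via approximate transport maps*, Acta Math. 217 (2016).

[GN] A. Guionnet, J. Novak, *Asymptotics of unitary multimatrix models: the Schwinger–Dyson lattice and topological recursion*, arXiv:1401.2703.

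[Ja] J. Jafarov, *Wilson loop expectations in SU(N) lattice gauge theory*, preprint, 2016.

[JNP] D. Jekel, E. Nikitopoulos, F. Parraud, *Asymptotic expansion for transport maps between laws of multimatrix models*, arXiv:2604.03213.

[Le] T. Lemoine, *The heat-kernel master field on $\mathbb Z^d$ at strong coupling*, arXiv:2606.28945.

[Lé] T. Lévy, *The master field on the plane*, Astérisque 388 (2017).

[Lü] M. Lüscher, *Trivializing maps, the Wilson flow and the HMC algorithm*, Comm. Math. Phys. 293 (2010).

[Ni] R. Nissim, *U(N) lattice Yang–Mills in the 't Hooft regime*, preprint, 2025.

[No] J. Novak, *Topological expansion of oscillatory BGW and HCIZ integrals at strong coupling*, arXiv:2203.10746.

[OS] K. Osterwalder, E. Seiler, *Gauge field theories on a lattice*, Ann. Physics 110 (1978).

[SZZ] H. Shen, R. Zhu, X. Zhu, *A stochastic analysis approach to lattice Yang–Mills at strong coupling*, arXiv:2204.12737.
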